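\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\RR{\mathbb R}\def\HH{\mathbb H}\def\TT{\mathbb T}
\def\cM{\mathcal M}\def\cE{\mathcal E}\def\cZ{\mathcal Z}
\def\bP{\mathbf P}\def\bM{\mathbf M}\def\fm{\mathfrak m}
\def\eps{\varepsilon}\def\dd{\mathrm d}\def\one{\mathbf 1}

\begin{document}

\title{\bfseries Large cells of hyperbolic Poisson line tessellations\\ and the Schwarzian field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The zero cell of an isometry invariant Poisson line tessellation of intensity $t$ in the hyperbolic plane is studied under the condition that its area is at least $a$. In the Euclidean plane a large cell is close to a disc, as conjectured by D.\,G.~Kendall. We show that this fails in the hyperbolic plane if $t\to\infty$ and $a$ is proportional to $t$. The cell then has a random limit shape. Its law is the Schwarzian field theory, a measure on circle diffeomorphisms known from two-dimensional quantum gravity, with parameter $\sigma^2=\lim\pi a/t$. We also determine the probability of the conditioning event up to a factor $1+o(1)$. The proofs rest on a formula of Blaschke--Petkantschin type which assembles the cell from three freely chosen arcs.
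\end{abstract}

\section{Introduction and statement of the results}

A central question of non-Euclidean stochastic geometry is which features of a Euclidean model survive a change of curvature, and what replaces the others. For Poisson processes of flats, Herold, Hug and Th\"ale \cite{HHT} and Betken, Hug and Th\"ale \cite{BHT} found that intersection volumes can have non-Gaussian fluctuations in hyperbolic space. The conjecture on this subject in \cite{BHT} was settled by B\"uhler and Hug \cite{BH}. For the cells cut out by hyperbolic Poisson hyperplanes, boundedness and various moments are understood \cite{BGR,BT,GKT22,GKT26}. The present paper is concerned with their shape.

The classical question here is Kendall's problem. Kendall conjectured that the zero cell of an isotropic Poisson line tessellation of $\RR^2$ is nearly circular if its area is large. This was proved by Kovalenko \cite{Ko} and extended to all dimensions and many size functionals in \cite{HRS,HS}. In Euclidean space, large area and high intensity are equivalent by scaling, but in curved spaces they are two separate parameters. On the sphere, round limit shapes for fixed size and high intensity were obtained in \cite{HR}; see also \cite{He} for hyperbolic mosaics. We identify a joint regime in which the curvature changes the answer, and we determine the new limit.

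Let $\mu_1$ be the invariant measure on the lines of the hyperbolic plane $\HH^2$, normalized as in \cite{BHT}. Thus the lines meeting a compact convex set of perimeter $L$ have measure $L/\pi$. Let $Z$ be the cell containing a fixed origin $o$ in the tessellation generated by a Poisson process with intensity measure $t\mu_1$. For $t>\pi/2$ it is almost surely a bounded convex polygon \cite{GKT22}. We write $A(P)$ and $L(P)$ for the area and the perimeter of a compact convex set $P$, and $d_h$ for the hyperbolic distance.

To describe the shape of $P$, let $\TT=\RR/\mathbb Z$ and let $(x_s)_{s\in\TT}$ run through $\partial P$ counterclockwise at constant speed, starting from a uniformly distributed point. Put
\[
D_P(s,s'):=\frac{2\sinh\big(d_h(x_s,x_{s'})/2\big)}{L(P)},\qquad s,s'\in\TT .
\]
Together with $L(P)$, this function determines $P$ up to isometry. For a disc of any radius it equals $\pi^{-1}|\sin\pi(s-s')|$. For an increasing $C^1$-diffeomorphism $\varphi$ of $\TT$ we put
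\[
D_\varphi(s,s'):=\frac{|\sin\pi(\varphi(s)-\varphi(s'))|}{\pi\sqrt{\varphi'(s)\varphi'(s')}} .
\]
The group $G={\rm PSL}_2(\RR)$ acts on $\TT$ through the identification of $x$ with the line $\RR(\cos\pi x,\sin\pi x)$, and $D_{g\circ\varphi}=D_\varphi$ for $g\in G$.

Next we recall the Schwarzian field theory, as constructed by Bauerschmidt, Losev and Wildemann \cite{BLW}. Let $\xi$ be a Brownian bridge on $[0,1]$ with variance parameter $\sigma^2$, let $\varphi(0)$ be independent and uniform on $\TT$, and let $\varphi'=e^{\xi}/\int_0^1e^{\xi}$. Denote by $\widetilde\cM_\sigma$ the law of $\varphi$ multiplied by the density
\[
\frac1{\sqrt{2\pi\sigma^2}}\exp\Big(\frac{2\pi^2}{\sigma^2}\int_0^1\varphi'(s)^2\,\dd s\Big).
\]
This is the rigorous meaning of the formal weight $\exp(\sigma^{-2}\int{\rm Sch}(\tan\pi\varphi))$, where Sch is the Schwarzian derivative. Normalize the Haar measure of $G$ so that $\{g:g^{-1}o\in P\}$ has measure $A(P)/(2\pi)$. By \cite{BLW}, $\widetilde\cM_\sigma$ is invariant under $\varphi\mapsto g\circ\varphi$, and its quotient $\cM_\sigma$ by the Haar measure has total mass
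\begin{equation}\label{eq:Z}
\cZ(\sigma)=\Big(\frac{2\pi}{\sigma^2}\Big)^{3/2}e^{2\pi^2/\sigma^2}.
\end{equation}
The measure $\cM_\sigma$ is the \textbf{Schwarzian field theory}. Throughout the paper we work in the regime
\begin{equation}\label{eq:regime}
t\to\infty,\qquad \pi a/t\to\sigma^2\in(0,\infty).
\end{equation}

\begin{theorem}[Limit shape of large cells]\label{thm:shape}
Assume \eqref{eq:regime}. Conditionally on $A(Z)\ge a$, the function $D_Z$ converges in distribution in $C(\TT^2)$ to $D_\varphi$, where $\varphi$ has law $\cM_\sigma/\cZ(\sigma)$.
\end{theorem}

The function $D_\varphi$ agrees with that of a disc only if $\varphi\in G$, which has probability zero. Hence Kendall's assertion fails in the regime \eqref{eq:regime}, and there is no deterministic limit shape at all. The Schwarzian field theory also governs the probability of a large cell.

\begin{theorem}[Exact tail asymptotics]\label{thm:tail}
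Assume \eqref{eq:regime}. Then
\[
\PP(A(Z)\ge a)\sim\frac1{2t}\Big(\frac{2\pi}{\sigma^2}\Big)^{3/2}\exp\Big(\frac{2\pi^2}{\sigma^2}-\lambda(t)(a+2\pi)\Big).
\]
Here $\lambda(t)$, defined in Section~\ref{sec:cycles}, depends on $t$ only and satisfies $\lambda(t)=t/\pi-(p_0+o(1))(t/\pi)^{1/3}$ with an absolute constant $p_0>0$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] In curvature $\kappa<0$, rescaling turns \eqref{eq:regime} into $t/\sqrt{|\kappa|}\to\infty$ and $\pi|\kappa|^{3/2}a/t\to\sigma^2$. The theorems therefore also describe cells of area of order $|\kappa|^{-3/2}$ at fixed intensity, as $\kappa\uparrow0$.
\item[(ii)] A disc of area $a$ has perimeter $a+2\pi-2\pi^2/a+O(a^{-2})$, which explains the term $2\pi^2/\sigma^2$. It also shows why the isoperimetric method of \cite{HRS,HR} does not reach our regime. A macroscopic change of shape alters the exponent of the void probability by $O(1)$, whereas the sides of the cell contribute a term of order $t^{4/3}$.
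\item[(iii)] The law of $Z$ is the area-weighted law of the typical cell \cite{GKT26}, and $A(Z)/a\to1$ in conditional probability by Lemma~\ref{lem:regular}. So Theorem~\ref{thm:shape} holds for the typical cell as well.
\item[(iv)] We do not treat higher dimensions or the regimes $a/t\to0$ and $a/t\to\infty$. The correlation functions of $\cM_\sigma$ and its behaviour as $\sigma\to0$ are studied in \cite{Lo}.
\end{itemize}
\end{remark}

In physics, the Schwarzian theory describes the Sachdev--Ye--Kitaev model at low temperature and the boundary of Jackiw--Teitelboim gravity. Its action was derived from long closed curves in $\HH^2$ in \cite{MSY}, and formula \eqref{eq:Z} goes back to \cite{SW}. Brownian and self-avoiding loops were proposed as regularizations in \cite{KS,SY,Ya}, at a physical level of rigour. We are not aware of an earlier theorem in which $\cM_\sigma$ is the scaling limit of a discrete model.

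The main obstacle in the proofs is that the boundary of $Z$ has to close up. It is removed by the following formula. An \emph{arc} is a polygonal path which turns left at each vertex and, together with its chord, bounds a convex polygon (a single segment is allowed). Up to orientation preserving isometries, it is given by its side lengths $s_1,\dots,s_n$ and exterior angles $\theta_1,\dots,\theta_{n-1}$. With $\tau:=t/\pi$ we define a measure on arcs by
\[
\Lambda:=\sum_{n\ge1}\tau^n\prod_{i=1}^n\dd s_i\prod_{i=1}^{n-1}\sin\theta_i\,\dd\theta_i .
\]
Three vertices $z_1,z_2,z_3$ of a convex polygon, in counterclockwise order, cut its boundary into arcs $\Gamma_j$ from $z_j$ to $z_{j+1}$ (indices modulo $3$). Let $\ell_j$ be the chord length of $\Gamma_j$, let $\vartheta_j$ be the exterior angle of the polygon at $z_j$, and let $\gamma_j$ be the angle of the triangle $z_1z_2z_3$ at $z_j$. The quantity $\Delta:=\sinh\ell_{j-1}\sinh\ell_j\sin\gamma_j$ does not depend on $j$. The three arcs determine the triangle, and hence the marked polygon.

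\begin{theorem}[Blaschke--Petkantschin type formula]\label{thm:BP}
Let $t>\pi/2$. Let $F\ge0$ be a measurable function of a polygon with three marked vertices, invariant under orientation preserving isometries. Then
\[
\EE\sum_{(z_1,z_2,z_3)}F(Z,z_1,z_2,z_3)=2\pi\int F\,A\,e^{-\tau L}\,\frac{\sin\vartheta_1\sin\vartheta_2\sin\vartheta_3}{\Delta}\,\Lambda^3(\dd(\Gamma_1,\Gamma_2,\Gamma_3)).
\]
The sum is over ordered counterclockwise triples of distinct vertices of $Z$, and the integral is over triples of arcs which fit together to a convex polygon.
\end{theorem}

We show that each arc, viewed from a suitable ideal point, is a Markov additive process with a Brownian limit. Markovian descriptions of random convex boundaries are familiar in the Euclidean plane, see \cite{Gr}. We then prove that $\cM_\sigma$ is obtained by gluing three Brownian arcs (Proposition~\ref{prop:glue}), which is a probabilistic version of gluing rules from \cite{KS,Ya}. Tightness comes from the Riesz rearrangement inequality, which was used in \cite{BHT} to maximize variances.

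\section{Preliminaries and preparations}

We put $\eps:=\tau^{-1/3}$ and $a_*:=a+2\pi$. Under \eqref{eq:regime}, $a$ is of order $\eps^{-3}$. Positive constants $c,C$ may change from line to line and do not depend on $t$.

\subsection{Poisson lines in the hyperbolic plane}

Let $\nu:=t\mu_1$. If a line is described by the position $s$ and the angle $\theta\in(0,\pi)$ at which it crosses a given line, then $\nu=\tau\sin\theta\,\dd s\,\dd\theta$, see \cite{Sa}. By the Mecke formula,
\begin{equation}\label{eq:Mecke}
\EE F(Z)=\sum_{n\ge3}\frac1{n!}\int F(P)e^{-\tau L(P)}\,\dd\nu^n,
\end{equation}
where the integral is over the $n$-tuples of lines which carry the sides of a convex $n$-gon $P\ni o$. The exterior angles of $P$ sum to $A(P)+2\pi$, and $A(P)\le L(P)$. Let $N(P)$ be the number of vertices. We call $P$ \emph{regular} if $L(P)\le(1+\eps)a$ and $N(P)\le a\eps^{-3/2}$.

\begin{lemma}\label{lem:regular}
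For large $t$, $\ \PP(A(Z)\ge a,\ Z\text{ is not regular})\le\exp(-\tau a-a\eps^{-5/4})$.
\end{lemma}

\begin{proof}
Let $k\ge7$ and consider $n$-gons $P\ni o$ with $k-1<L\le k$. The first side lies on a line within distance $k$ of $o$, and the vertex at its end lies in an interval of length $2k$ on this line. The other lines are determined by $n-2$ side lengths with sum at most $k$ and $n-1$ angles with sum at most $2k$. By \eqref{eq:Mecke} and $\sin\theta\le\theta$,
\[
\EE[2^{N};\,k-1<L\le k]\le C\tau ke^{k}e^{-\tau(k-1)}\sum_{n\ge3}2^n\tau^{n-1}\frac{k^{n-2}}{(n-2)!}\frac{(2k)^{2n-2}}{(2n-2)!}\le e^{-\tau(k-1)+Ck/\eps},
\]
where we used $(3j)!\le27^jj!(2j)!$. After summation over $k$, the event $L>(1+\eps)a$ has probability at most $\exp(-\tau a-a\eps^{-2}+Ca/\eps)$. The event $\{L\ge a,\,N>a\eps^{-3/2}\}$ has probability at most $2^{-a\eps^{-3/2}}\exp(-\tau a+Ca/\eps)$.
\end{proof}

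\subsection{Arcs in the upper half-plane}\label{sec:chart}

Place an arc $\Gamma$ in the upper half-plane model with initial point $(0,1)$ and end point $(X,e^H)$, where $X>0$. Let $\psi$ be the angle between the arc and the positive $x$-direction, with initial value $\psi^-$ and final value $\psi^+$. Let $\ell$ be the chord length. At the initial and the end point, let $\beta^-,\beta^+$ be the angles between the arc and its chord, and let $\zeta^-,\zeta^+$ be the angles between the chord and the upward vertical. Then
\begin{gather}
\psi^-=\tfrac\pi2-\zeta^--\beta^-,\qquad\psi^+=-\tfrac\pi2+\zeta^++\beta^+,\label{eq:psi}\\
2\cosh\ell=e^{-H}(1+X^2+e^{2H}),\qquad\sinh\ell\,\sin\zeta^-=Xe^{-H},\qquad\sinh\ell\,\sin\zeta^+=X.\label{eq:trig}
\end{gather}
If the arc is rotated about its initial point, then $e^{-H}=\cosh\ell-\sinh\ell\cos\zeta^-$ shows that $|\dd H|=X|\dd\psi^-|$. So every arc with $\ell>1$ and every probability density $\chi$ on $[-1,1]$ satisfy
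\begin{equation}\label{eq:gauge}
\int\chi(H)X\,\dd\psi^-=1 .
\end{equation}

The map $(x,y)\mapsto(x,x^2+y^2)$ takes geodesics to straight lines. Hence, if $|\psi^\pm|<\pi/2$, the arc is a graph over the $x$-axis and $|\psi|<\pi/2$ throughout. We parametrize it by $\alpha\in[0,T]$, where $\dd\alpha=\dd x/y$, and call $T$ its \emph{duration}. Then $\psi$ decreases at unit speed and jumps up by the exterior angle at each vertex. We call any such function with values in $(-\pi/2,\pi/2)$ a \emph{path}. Every path comes from an arc, and with $H_\alpha=\log y$ we have
\begin{equation}\label{eq:HX}
H_\alpha=\int_0^\alpha\tan\psi,\qquad X=\int_0^Te^{H_\alpha}\dd\alpha,\qquad L(\Gamma)=\int_0^T\sec\psi,
\end{equation}
where $L(\Gamma)$ is the length of the arc. If $\psi$ decreases from $\psi'$ to $\psi''$ along a side, then $e^{H_\alpha}$ is multiplied by $\cos\psi''/\cos\psi'$, and the side length satisfies $|\dd s|=\sec\psi''\,|\dd\psi''|$. Thus, for any $\lambda\in\RR$,
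\begin{equation}\label{eq:Q}
\begin{gathered}
e^{-\tau L(\Gamma)}\,\dd\psi^-\Lambda(\dd\Gamma)=e^{-H/2-\lambda T}\,\mathsf Q(\dd\Gamma),\\
\mathsf Q:=e^{-\int_0^T(\tau\sec\psi-\lambda)}\prod_{\text{sides}}\frac{\tau\,\dd\psi'\dd\psi''}{\sqrt{\cos\psi'\cos\psi''}}\prod_{\text{jumps}}\sin\theta .
\end{gathered}
\end{equation}

\subsection{Decomposition into cycles}\label{sec:cycles}

A \emph{cycle} is a path from $0$ to $0$ with no zero in between. Let $\bP$ be the measure on cycles with the factor $\exp(-\int(\tau\sec\psi-\lambda))$ and, for each jump from $\psi''$ to $\psi'$, the factor
\[
\frac{\tau\sin(\psi'-\psi'')}{\sqrt{\cos\psi'\cos\psi''}}\,\dd\psi'\dd\psi''.
\]
A cycle consists of a negative part, a jump across $0$ and a positive part. Let $u$ be the Markov process started at $0$ which increases at unit speed and jumps from $u$ to $\tilde u\in(0,u)$ at rate $\tau\sec u\,\sin(u-\tilde u)\,\dd\tilde u$. Its total jump rate is $\tau(\sec u-1)$. A comparison of densities shows that a negative part $\psi=-u$ of duration $\alpha$ has weight
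\[
\sec u_\alpha\,\exp\Big(-\frac12\int_0^\alpha\tan u-(\tau-\lambda)\alpha\Big)\dd\alpha
\]
relative to the law of $u$. The same holds for the time reversal of a positive part. Let $u'$ be an independent copy of $u$. The jump across $0$ contributes $\tau\sin(u_\alpha+u'_{\alpha'})$. Now rescale by
\[
U_s=\eps^{-1}u_{\eps s},\qquad Y_s=\eps^{-1}\tan u_{\eps s},\qquad J_s=\int_0^sY,\qquad\lambda=\tau-p/\eps .
\]
Then $\bP$ is the joint law of the two processes, stopped at times $s$ and $s'$, multiplied by
\begin{equation}\label{eq:cycle}
(Y_s+Y'_{s'})\,e^{-\eps^2(J_s+J'_{s'})/2}\,e^{-p(s+s')}\,\dd s\,\dd s'.
\end{equation}
The cycle has duration $T=\eps(s+s')$ and height increment $H=\eps^2(J'_{s'}-J_s)$. In particular, $H$ is symmetric given $T$.

For $s\le1/\eps$ we have $Y_s\le2s$ and $J_s\le s^2$, and the jump rate of $U$ is at most $s^2$. Moreover, $\int_0^xY_se^{-\eps^2J_s/2}\dd s\le\min\{J_x,2\eps^{-2}\}$. Hence the density $f_\eps$ of $T/\eps$ under $\bP$ satisfies
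\begin{equation}\label{eq:dens}
f_\eps(x)\le4x^2e^{-px},\qquad x>0 .
\end{equation}
As $\eps\to0$, the law of $U$ on bounded time intervals converges in total variation. The limit increases at unit speed and jumps from $U$ to $\tilde U\in(0,U)$ at rate $(U-\tilde U)\,\dd\tilde U$. We refer to it, with $Y=U$, as the case $\eps=0$. For $\eps=0$ the total mass of \eqref{eq:cycle} is $2p^{-1}\int_0^\infty e^{-ps}\EE U_s\,\dd s$. This decreases continuously from $\infty$ to $0$ as $p$ runs through $(0,\infty)$, so it equals $1$ at a unique $p_0>0$. By \eqref{eq:dens} and monotonicity, for large $t$ there is a unique $p_\eps>0$ for which $\bP$ is a probability measure, and $p_\eps\to p_0$. From now on
\[
\lambda=\lambda(t):=\tau-p_\eps/\eps,\qquad m_\eps:=\int xf_\eps(x)\,\dd x\longrightarrow m_0\in(0,\infty).
\]

\begin{lemma}\label{lem:var}
For $\eps=0$ and $p=p_0$, the variable $J'_{s'}-J_s$ has variance $m_0$ under \eqref{eq:cycle}.
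\end{lemma}

\begin{proof}
For $\eps=0$, the measure \eqref{eq:cycle} lives on cycles of a real-valued path $\Psi$. It has the factor $\exp(-\int(p+\Psi^2/2))$ and, for each jump, the factor $(\Psi'-\Psi'')\,\dd\Psi'\dd\Psi''$. Also $J'_{s'}-J_s=\int\Psi$. Let $\Phi(\theta,p)$ be the integral of $\exp(\theta\int\Psi)$ over all cycles.

The generator of $U$ maps $K+U$ to $1-U^3/3$. Given $\delta>0$ and $K=2/\delta$, we have $1-U^3/3+\theta U(K+U)\le\delta(K+U)$ for all $U\ge0$ if $\theta>0$ is small. Hence $\EE e^{\theta J_s}\le e^{\delta s}$, and $\Phi$ is finite and analytic near $(0,p_0)$.

Let $R_b(p)$ be the total weight of the paths which start at level $b$ and end at some later passage through $b$ between two jumps. Completing the square and translating $\Psi$ by $\theta$ gives
\[
\sum_{n\ge1}\Phi(\theta,p+\theta^2/2)^n=R_{-\theta}(p).
\]
To a path counted by $R_{b'}$, attach an initial piece from $b$ to $b'$ and a final piece from $b'$ to $b$, each with exactly one jump. The three parts can be recovered from the result, so $R_b(p)\ge cR_{b'}(p)$ with $c=c(b,b',p)>0$. Therefore $\Phi(\theta,p+\theta^2/2)<1$ if and only if $\Phi(0,p)<1$, that is, $p>p_0$. By continuity, $\Phi(\theta,p_0+\theta^2/2)=1$ for small $\theta$. Differentiating twice at $\theta=0$ proves the claim.
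\end{proof}

\subsection{A local invariance principle}

A sequence of $n$ cycles forms a path, whose duration we again call $T$ and which we extend periodically. Let $\fm$ be the measure on the time axis which gives each jump a mass equal to its size. It differs from Lebesgue measure by at most $\pi$ on every interval, and the $\fm$-mass of a cycle is its duration. Let $\bM$ be the measure under which $n\ge1$ is chosen by counting measure, the cycles by $\bP^{\otimes n}$, and a marked jump in the first cycle by $\fm$. Put $r:=\lambda(T-a_*)$.

\begin{lemma}\label{lem:donsker}
Under $\bM$, the duration $T$ has a density bounded by $C$. For $R>0$, the image of $\lambda\bM|_{\{|r|\le R\}}$ under $(r,(H_{sT})_{s\in[0,1]})$ converges weakly to the product of Lebesgue measure on $[-R,R]$ and the law of a Brownian motion with variance parameter $\sigma^2$. Outside a subset of $\{|r|\le R\}$ whose $\lambda\bM$-measure tends to zero,
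\begin{itemize}
\item[\rm(a)] every cycle has duration at most $2\sqrt\eps$, so that $|\psi|\le2\sqrt\eps$;
\item[\rm(b)] the marked jump has size at least $2\eps^2$, and the jumps of size less than $2\eps^2$ have total size $o(a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hat f_\eps(z)=\int e^{zx}f_\eps(x)\,\dd x$. By \eqref{eq:dens}, $\hat f_\eps\to\hat f_0$ uniformly on $\{\Re z\le p_0/2\}$. By the Riemann--Lebesgue lemma and Rouch\'e's theorem, there is $c>0$ such that, for small $\eps$, the only zero of $1-\hat f_\eps$ in $\{\Re z\le c\}$ is a simple zero at $0$, and $1-\hat f_\eps$ is uniformly bounded away from zero on $\{\Re z=c\}$. By Plancherel's theorem, $\hat f_\eps^2$ has bounded $L^1$-norm on vertical lines. Shifting the contour in the inversion formula for $\hat f_\eps^2/(1-\hat f_\eps)$ shows that $\rho_\eps:=\sum_{n\ge1}f_\eps^{*n}$ satisfies
\begin{equation}\label{eq:renewal}
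|\rho_\eps(x)-1/m_\eps|\le Ce^{-cx},\qquad x>0 .
\end{equation}
The $\bM$-density of $T$ at $\eps x$ is the value at $x$ of $xf_\eps+(xf_\eps)*\rho_\eps$, so it is bounded.

Let $\bP^*$ be the law of an infinite sequence of independent cycles, the first one being biased by its duration and marked. Then $\bM$ is $\eps m_\eps$ times the sum over $n$ of the laws of the first $n$ cycles. Let $k$ be the index of the first cycle that ends after $a_*-\sqrt\eps$, and let $T_k$ be the time at which it ends. The mean of $k$ is $O(\eps^{-4})$. By \eqref{eq:dens}, with $\bP^*$-probability tending to one, each of the first $k$ cycles has duration at most $\sqrt\eps/2$.

On $\{|r|\le R\}$ we have $n\ge k$ for large $t$. The term $n=k$ requires a last cycle of duration at least $\sqrt\eps/2$, so its contribution to the density of $T$ tends to zero by \eqref{eq:dens}. Given the first $k$ cycles, the terms $n>k$ contribute the density $m_\eps\rho_\eps((T-T_k)/\eps)$. By \eqref{eq:renewal} this is bounded, and it tends to $1$ uniformly if $T_k\le a_*-\sqrt\eps/2$. Hence the joint law of $r$ and the first $k$ cycles under $\lambda\bM|_{\{|r|\le R\}}$ differs from ${\rm Leb}\otimes\bP^*$ by $o(1)$ in total variation. The remaining cycles have total duration at most $2\sqrt\eps$. This proves (a), and it remains to argue under $\bP^*$.

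A cycle of duration at most $1$ has symmetric height increment with $|H|\le T^2$. By \eqref{eq:dens} and Lemma~\ref{lem:var}, the truncated increments have variance $\eps^4(m_0+o(1))$ and fourth moment $O(\eps^8)$. The number of cycles up to time $sa$ is $sa/(\eps m_0)+o(a/\eps)$ in probability, uniformly in $s\in[0,1]$. Since $a\eps^3\to\sigma^2$, Donsker's theorem for triangular arrays gives the Brownian limit at the ends of the cycles. By (a), $H_\alpha$ varies by $O(\eps)$ within a cycle.

Finally, by \eqref{eq:cycle} and the bound on the jump rate, the number of jumps of a cycle has bounded expectation on $\{T\le1\}$. So the jumps smaller than $2\eps^2$ have expected total size $O(\eps^2)$ in such a cycle, whereas the mean duration is $\eps m_\eps$. Together with Wald's identity this gives (b).
\end{proof}

\subsection{Gluing three Brownian arcs}

Let $B$ be a Brownian motion with variance parameter $\sigma^2$, and let $0=s_1<s_2<s_3<s_4=1$. For $j=1,2,3$ and $s\in[s_j,s_{j+1}]$ define
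\[
B_j(s):=B(s)-B(s_j),\qquad v_j(s):=e^{-B_j(s)/2}\Big(1,\int_{s_j}^se^{B_j}\Big)\in\RR^2,
\]
\[
h_j:=B_j(s_{j+1}),\qquad D_j:=\det(v_j(s_j),v_j(s_{j+1}))=e^{-h_j/2}\int_{s_j}^{s_{j+1}}e^{B_j}.
\]
Choose $V_1,V_2,V_3\in\RR^2$ such that $\det(V_j,V_{j+1})=D_j$, where $V_4:=-V_1$. They are unique up to ${\rm SL}_2(\RR)$. Move each $v_j$ by an element of ${\rm SL}_2(\RR)$ so that it runs from $V_j$ to $V_{j+1}$. This gives a curve $v$ on $[0,1]$, and we put $D_B(s,s'):=|\det(v(s),v(s'))|$. With the indices of $D_j$ taken modulo $3$, let
\begin{equation}\label{eq:E}
\cE:=\frac2{\sigma^2}\sum_{j=1}^3\Big(\frac{2\cosh(h_j/2)}{D_j}-\frac{D_{j+1}}{D_{j-1}D_j}\Big).
\end{equation}

\begin{proposition}\label{prop:glue}
For all probability densities $\chi_1,\chi_2,\chi_3$ on $\RR$ and all measurable $f\ge0$,
\[
\int f(D_\varphi)\,\cM_\sigma(\dd\varphi)=8\pi^2\,\EE\big[f(D_B)\,\chi_1(h_1)\chi_2(h_2)\chi_3(h_3)\,e^{\cE}\big].
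\]
\end{proposition}

\begin{proof}
\emph{Step 1: a loop measure.} With $\varphi$ we associate the curve $v=(\pi\varphi')^{-1/2}(\cos\pi\varphi,\sin\pi\varphi)$, defined up to sign. Then $v(1)=-v(0)$ and $D_\varphi(s,s')=|\det(v(s),v(s'))|$, and $G$ acts linearly on $v$. The coordinates $\omega=\arg v$ and $\eta=-2\log|v|$ satisfy $\dd\omega=e^\eta\dd s$. Let $\mathsf P_V$ be the law of such a curve, started at $V$, when $\eta$ is a Brownian motion with variance parameter $\sigma^2$. This diffusion has transition densities \cite{Yor}.

Pin it to arrive at $-V$ after half a turn at time $1$, without normalizing, and integrate over $V\in\RR^2/\{\pm1\}$. The resulting loop measure does not depend on the reference measure, provided the same one is used for pinning and integrating, and it is invariant under shifts of time. Computing it with $\dd\omega\,\dd\eta$, the integral over $\eta(0)$ absorbs the constraint $\omega(1)-\omega(0)=\pi$. This shows that $\widetilde\cM_\sigma$ is the loop measure weighted by $\exp(2\sigma^{-2}\int e^{2\eta})$. Below we use Lebesgue measure $\dd V$.

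\emph{Step 2: an invariant kernel.} Put $c_V(W):=\cot(\arg W-\arg V)/|V|^2$. Then
\begin{equation}\label{eq:cot}
c_V(W)-c_V(W')=\frac{\det(W,W')}{\det(V,W)\det(V,W')}.
\end{equation}
Consider curves of a fixed duration which start at $V$ and turn by less than $\pi$. Write $W$ for the end point, $D=\det(V,W)$, and $[\,\cdot\,]$ for increments along the curve. Define
\[
\mathsf K_V:=\exp\Big(\frac2{\sigma^2}\Big(\int e^{2\eta}+c_V(W)-c_W(V)\Big)-\frac{[\eta]}2\Big)\mathsf P_V .
\]
Let $q$ be a linear form with $q(V)>0$. Let $\mathsf P^q_V$ be the law under which $-2\log q(v)$, instead of $\eta$, is the Brownian motion, and put $h=[-2\log q(v)]$. We claim that on the curves which stay in $\{q>0\}$,
\begin{equation}\label{eq:K}
\mathsf K_V=\exp\Big(\frac{4\cosh(h/2)}{\sigma^2D}-\frac h2\Big)\mathsf P^q_V .
\end{equation}
After a rotation and a rescaling of $q$, we may take $q(v)=|v|\cos\omega$. Then $\dd(-2\log q(v))=\dd\eta+b\,\dd s$ with $b=2e^\eta\tan\omega$, and It\^o's formula gives $\dd b=b\,\dd\eta+(\sigma^2b/2+2e^{2\eta}\sec^2\omega)\,\dd s$. By Girsanov's theorem, localized inside $\{q>0\}$,
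\[
\frac{\dd\mathsf P^q_V}{\dd\mathsf P_V}=\exp\Big(-\frac1{\sigma^2}\int b\,\dd\eta-\frac1{2\sigma^2}\int b^2\Big)=\exp\Big(\frac2{\sigma^2}\int e^{2\eta}-\frac{[b]}{\sigma^2}+\frac{h-[\eta]}2\Big).
\]
Since $b=2c_v((0,1))$, formula \eqref{eq:cot} yields $[b]/2=2\cosh(h/2)/D+c_W(V)-c_V(W)$. This proves \eqref{eq:K}. The right side of \eqref{eq:K} is equivariant under ${\rm SL}_2(\RR)$, and every curve considered lies in some half-plane. Hence $(\mathsf K_V)$ is equivariant.

\emph{Step 3: dividing by the group.} Let $g\in{\rm SL}_2(\RR)$ have columns $V$ and $W/D$, and define the Haar measure $\dd g$ by $\dd V\dd W=D\,\dd D\,\dd g$. For $g=k_\omega\left(\begin{smallmatrix}\varrho&n\varrho\\0&1/\varrho\end{smallmatrix}\right)$, with $k_\omega$ the rotation by $\omega$, we have $\dd g=\varrho\,\dd\varrho\,\dd\omega\,\dd n$. The point $g^{-1}\mathrm i=-n+\mathrm i\varrho^{-2}$ has area element $2\varrho\,\dd\varrho\,\dd n$. So on $G$, where $\omega\in[0,\pi)$, the measure $\dd g$ is $\pi^2$ times the Haar measure fixed in the introduction.

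By Step 2, $\dd V\,\mathsf K_V=\dd g\otimes\mathsf L$ for a measure $\mathsf L$ on curves modulo ${\rm SL}_2(\RR)$. To find it, take $V=(1,0)$, so that $W=(nD,D)$, and let $q$ be the first coordinate. For $n>0$ we have $e^{-h/2}=nD$ and $|\dd h|=2De^{h/2}|\dd n|$. Thus $2De^{h/2}\chi_j(h)$ has integral $1$ with respect to $\dd n$. By \eqref{eq:K}, the measure $\mathsf L=\mathsf L_j$ for the duration $s_{j+1}-s_j$ is the law of $v_j$ modulo ${\rm SL}_2(\RR)$, weighted by
\[
2D_j\,\chi_j(h_j)\exp\big(4\cosh(h_j/2)/(\sigma^2D_j)\big).
\]
The measure $\mathsf K_V$ pinned at $W$ is the disintegration of $\mathsf L$ with respect to $D\,\dd D$.

Now cut the loop at $s_1,s_2,s_3$, let $V_j=v(s_j)$, and use the Markov property. The increments $[\eta]$ of the three pieces sum to zero. By \eqref{eq:cot}, the terms $c_{V_j}(V_{j+1})-c_{V_{j+1}}(V_j)$ sum to $\sum_jD_{j+1}/(D_{j-1}D_j)$. Finally, $\dd V_1\dd V_2\dd V_3=\dd g\,\dd D_1\dd D_2\dd D_3$. Therefore
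\[
\widetilde\cM_\sigma=\dd g\otimes\exp\Big(-\frac2{\sigma^2}\sum_j\frac{D_{j+1}}{D_{j-1}D_j}\Big)\prod_j\frac{\mathsf L_j}{D_j},
\]
which is the assertion.
\end{proof}

\section{Proofs of Theorems \ref{thm:shape} and \ref{thm:tail}}

\subsection{Good triples}

Fix $M>0$. A counterclockwise triple of vertices is called \emph{good} if, for $j=1,2,3$,
\begin{equation}\label{eq:good}
\ell_j\ge2\log a-M,\qquad\vartheta_j\ge\eps^2,\qquad\beta_j^\pm\ge\pi/4,
\end{equation}
where $\beta_j^\pm$ are the angles between $\Gamma_j$ and its chord. Put
\[
w_M(P):=\frac2{(A(P)+2\pi)^3}\sum_{\text{good triples}}\vartheta_1\vartheta_2\vartheta_3\ \le\ 1 .
\]
The next lemma is deterministic. It will take the place of a tightness estimate.

\begin{lemma}\label{lem:good}
There is an absolute constant $C$ such that $w_M(P)\ge1-Ce^{-M/2}-o(1)$, uniformly over all regular polygons with $A(P)\ge a$.
\end{lemma}

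\begin{proof}
Choose three vertices independently, with probabilities proportional to the exterior angles. Since $w_M$ is the probability that they form a good triple in one of the two orientations, it suffices to bound the probability that each condition in \eqref{eq:good} fails.

\emph{Chord lengths.} Attach to each vertex the sector of radius $1$ spanned by the outer normals. These sectors are disjoint, their areas are $(\cosh1-1)$ times the exterior angles, and their union $S$ has area of order $a$. Let $S^*$ be a disc of the same area. By the Riesz rearrangement inequality \cite[Theorem 2]{BS} (see also \cite[Section 6]{BHT}), the measure of $\{(x,y)\in S^2:d_h(x,y)\le\ell\}$ does not decrease when $S$ is replaced by $S^*$. If $x\in S^*$ has distance $h$ from $\partial S^*$, then $S^*$ lies in a horodisc whose boundary has distance $h$ from $x$. So the points of $S^*$ within distance $\ell$ of $x$ have area at most
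\[
\int_{e^{-h}}^\infty2\sqrt{2y\cosh\ell}\;y^{-2}\,\dd y\le Ce^{(\ell+h)/2}.
\]
The area element of $S^*$ at depth $h$ is at most $Cae^{-h}\dd h$, so the above set of pairs has measure at most $Cae^{\ell/2}$. Taking $\ell=2\log a-M+2$ shows that the first condition fails with probability at most $Ce^{-M/2}$.

\emph{Exterior angles.} The second condition fails with probability at most $3N\eps^2/a\le3\sqrt\eps$.

\emph{Angles with the chords.} Fix a vertex $z'$ and use polar coordinates $(\varrho,\omega)$ around it. Let $\psi\in[-\pi/2,\pi/2]$ be the angle between $\partial P$ and the circles around $z'$, counted positive towards $z'$. It jumps up by the exterior angle at each vertex. Along the sides, $\cos\psi\,\dd s=\sinh\varrho\,\dd\omega$ and $-\dd\psi=\cosh\varrho\,\dd\omega\le\dd s+\dd\omega$. Since $A=\int(\cosh\varrho-1)\,\dd\omega\le\int\cos\psi\,\dd s$, regularity gives
\[
\int(1-\cos\psi)\,\dd s\le L-A\le\eps a .
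\]
So the total decrease of $\psi$ within $I=\{|\psi|>\pi/8\}$ is at most $C\eps a+\pi$, and its total increase within $I$ is at most $C\eps a+2\pi$. Suppose that a side at a vertex $z$ makes an angle less than $\pi/4$ with the segment $[z,z']$. Then the jump at $z$ starts below $-\pi/4$ or ends above $\pi/4$, so at least one eighth of it lies in $I$. The exterior angles at such vertices therefore sum to $O(\eps a)$, and the third condition fails with probability $O(\eps)$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorems \ref{thm:shape} and \ref{thm:tail}]
Let $f\ge0$ be bounded and continuous on $C(\TT^2)$, and let $\bar f$ be its average over simultaneous shifts of both arguments. Put $Q:=\lambda^{-1}e^{-\lambda a_*}$. We show that
\begin{equation}\label{eq:goal}
Q^{-1}\,\EE[\bar f(D_Z);\,A(Z)\ge a]\longrightarrow\frac1{2\pi}\int f(D_\varphi)\,\cM_\sigma(\dd\varphi).
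\end{equation}
For $f=1$ this is Theorem~\ref{thm:tail}, by \eqref{eq:Z} and $\lambda\sim t/\pi$. Dividing by this case gives Theorem~\ref{thm:shape}. In Steps 1--3 we fix $M$, allow constants to depend on it, and study
\[
I_M:=\EE[\bar f(D_Z)\,w_M(Z);\,A(Z)\ge a].
\]

\paragraph{Step 1: an exact formula.}
Choose continuous probability densities $\chi_1,\chi_2,\chi_3$ with compact supports in $(0,1)$, $(-1,0)$ and $(-1,1)$, respectively. Apply Theorem~\ref{thm:BP} to $I_M$ and insert \eqref{eq:gauge}, with $\chi_j$, for the arc $\Gamma_j$. The quantities of Section~\ref{sec:chart} for this arc carry the index $j$. Since $|H_j|\le1$ and $\ell_j\ge2\log a-M$, formula \eqref{eq:trig} gives $\zeta_j^\pm\le C/a$. We have
\[
\vartheta_j+\gamma_j+\beta_{j-1}^++\beta_j^-=\pi,
\]
so that $\beta_j^\pm\in[\pi/4,3\pi/4]$ and $\gamma_j\le\pi/2$. By \eqref{eq:psi}, each arc is a graph when $t$ is large, and
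\[
\vartheta_j=\Theta_j+\delta_j,\qquad\text{where}\quad\Theta_j:=\psi_j^--\psi_{j-1}^+,\quad\delta_j:=\zeta_{j-1}^++\zeta_j^--\gamma_j\le C/a .
\]
As $\vartheta_j\ge\eps^2$ and $a$ is of order $\eps^{-3}$, it follows that $\vartheta_j/2\le\Theta_j\le\pi/2$.

The three paths therefore join to one periodic path with three marked jumps of sizes $\Theta_1,\Theta_2,\Theta_3$. Its period $T$ equals the sum of all its jumps, so the Gauss--Bonnet formula gives
\begin{equation}\label{eq:area}
A+2\pi=T+\delta_1+\delta_2+\delta_3 .
\end{equation}
Since $H_1>0>H_2$, the path takes both signs and hence has a zero. Starting at the last zero before the first marked jump, we decompose it into cycles. Let $\alpha_1<\alpha_2<\alpha_3<\alpha_1+T$ be the times of the marked jumps. By the definitions of $\mathsf Q$ and $\bP$, the measure $\prod_j\Theta_j\sin\Theta_j\,\mathsf Q(\dd\Gamma_j)$ becomes $\dd\bM\,\fm(\dd\alpha_2)\fm(\dd\alpha_3)$. With \eqref{eq:Q} we arrive at
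\begin{equation}\label{eq:exact}
\frac{I_M}Q=4\pi\int\lambda\,\dd\bM\iint\frac{\fm(\dd\alpha_2)\fm(\dd\alpha_3)}{T^2}\;e^{-r}\,\one\{A\ge a\}\,\one\{\text{good}\}\,\bar f(D_P)\,\Xi,
\end{equation}
where $P$ is the polygon assembled from the three arcs and
\[
\Xi:=\frac{AT^2}{(A+2\pi)^3}\cdot\prod_{j=1}^3\frac{\vartheta_j\sin\vartheta_j}{\Theta_j\sin\Theta_j}\cdot\frac1\Delta\prod_{j=1}^3\chi_j(H_j)X_je^{-H_j/2}.
\]

\paragraph{Step 2: the integrand is bounded.}
By \eqref{eq:area}, $T\le A+3\pi$, and $A\ge a$ implies $r\ge-C$. The second factor of $\Xi$ is bounded because $\vartheta_j/2\le\Theta_j\le\pi/2$. By \eqref{eq:trig}, $X_je^{-H_j/2}\le e^{\ell_j/2}$. The law of cosines reads
\begin{equation}\label{eq:cos}
\cosh\ell_{j+1}=\cosh(\ell_{j-1}-\ell_j)+2\sinh\ell_{j-1}\sinh\ell_j\,\sin^2(\gamma_j/2).
\end{equation}
Applying it with $\ell_{j+1}$ the longest side, and using $\gamma_j\le\pi/2$, we get $\Delta\ge c\,e^{(\ell_1+\ell_2+\ell_3)/2}$. Thus $\Xi\le C$ on the domain of integration. By the density bound in Lemma~\ref{lem:donsker}, the part $r>R$ of \eqref{eq:exact} is at most $Ce^{-R}$.

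\paragraph{Step 3: the integrand converges.}
By Lemma~\ref{lem:donsker}, on $\{|r|\le R\}$ the variables $(r,H_{T\cdot},\alpha_2/T,\alpha_3/T)$ converge weakly to $(r,B,s_2,s_3)$, where $r$ and $0<s_2<s_3<1$ are distributed according to Lebesgue measure. Up to a negligible set, we may assume that (a) of that lemma holds and that $\Theta_j\ge2\eps^2$ for all $j$. Consider a sequence of such configurations along which the four variables converge, the convergence of $H_{T\cdot}$ being uniform. Then $\alpha_1/T\to0$, and \eqref{eq:HX}, \eqref{eq:trig} and \eqref{eq:cos} give
\begin{gather*}
H_j\to h_j,\qquad\frac{X_je^{-H_j/2}}a\to D_j,\qquad\frac{e^{\ell_j/2}}a\to D_j,\qquad\frac\Delta{a^3}\to\frac{D_1D_2D_3}2,\\
a(\zeta_j^-+\zeta_j^+)\to\frac{4\cosh(h_j/2)}{D_j},\qquad a\gamma_j\to\frac{2D_{j+1}}{D_{j-1}D_j}.
\end{gather*}
In particular, the chords form a triangle, $\delta_j=O(\eps^3)$, $\vartheta_j/\Theta_j\to1$ and $\beta_j^\pm\to\pi/2$. So the polygon is convex, the last two conditions in \eqref{eq:good} hold, and $\Xi\to2\prod_j\chi_j(h_j)$. Since $\lambda/a\to\sigma^{-2}$, we also have $\lambda(\delta_1+\delta_2+\delta_3)\to\cE$, with $\cE$ as in \eqref{eq:E}. By \eqref{eq:area}, the indicators in \eqref{eq:exact} converge to
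\[
\one\{r>-\cE\}\,\one\{\min\nolimits_jD_j>e^{-M/2}\},
\]
except on a null set of limit points.

It remains to check that $D_P\to D_B$ uniformly when $\partial P$ is started at $z_1$. Represent a point $(x,y)$ by the matrix
\[
S=\frac1y\begin{pmatrix}1&x\\x&x^2+y^2\end{pmatrix}.
\]
Orientation preserving isometries act by $S\mapsto gSg^\top$ with $g\in{\rm SL}_2(\RR)$. The bilinear form $\langle S,S'\rangle={\rm tr}({\rm adj}(S)S')$ equals $2\cosh d_h$ on points, and $\langle vv^\top,v'v'^\top\rangle=\det(v,v')^2$. After dilating the half-plane by $1/a$, formula \eqref{eq:HX} shows that $S/a\to v_jv_j^\top$ uniformly along $\Gamma_j$. The Gram matrix of the matrices $S(z_j)/a$ converges to the nonsingular Gram matrix of the $V_jV_j^\top$. So we can position the triangle such that $S(z_j)/a\to V_jV_j^\top$. The isometries which attach the arcs to the triangle then converge to the maps used to define $v$. Hence $S/a\to vv^\top$ uniformly along $\partial P$. By (a) and \eqref{eq:HX}, arc length and duration differ by a factor $1+O(\eps)$. Since $(2\sinh(d_h/2))^2=2\cosh d_h-2$, it follows that $D_P\to D_B$.

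By Step 2 and the extended continuous mapping theorem, we may pass to the limit in \eqref{eq:exact}. Using $\int_{-\cE}^\infty e^{-r}\dd r=e^\cE$ and then Proposition~\ref{prop:glue}, we obtain
\begin{align*}
\lim\frac{I_M}Q&=8\pi\iint_{0<s_2<s_3<1}\EE\Big[\bar f(D_B)\prod_j\chi_j(h_j)\,e^{\cE};\ \min_jD_j>e^{-M/2}\Big]\dd s_2\dd s_3\\
&=\frac1\pi\iint_{0<s_2<s_3<1}\int\bar f(D_\varphi)\,\one\{\min\nolimits_jD_\varphi(s_j,s_{j+1})>e^{-M/2}\}\,\cM_\sigma(\dd\varphi)\,\dd s_2\dd s_3 .
\end{align*}

\paragraph{Step 4: removing the weight.}
As $M\to\infty$, the last expression increases to the right side of \eqref{eq:goal}, because $\cM_\sigma$ is invariant under shifts of the parameter. Since $Q\ge\tau^{-1}e^{-\tau a-2\pi\tau}$, the probability in Lemma~\ref{lem:regular} is $o(Q)$. By Lemma~\ref{lem:good}, for large $M$,
\[
I_M\le\EE[\bar f(D_Z);\,A(Z)\ge a]\le\frac{I_M}{1-Ce^{-M/2}-o(1)}+o(Q).
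\]
Letting first $t\to\infty$ and then $M\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{thm:BP}}

Identify the orientation preserving isometries with the unit tangent vectors of $\HH^2$, and in this section let $\dd g$ be area times angle. Extend $\nu$ to oriented lines by counting both orientations. A unit tangent vector is an oriented line with a point on it, and $\nu(\dd E)\,\dd s=\tau\,\dd g$, where $s$ is arc length on the line $E$. The line of each further side of an arc has measure $\tau\sin\theta_i\,\dd s_i\,\dd\theta_i$. Consequently, $\dd g\,\Lambda(\dd\Gamma)$ is the measure on arcs placed in $\HH^2$ under which the oriented side lines are chosen by $\nu$, and the two end points by arc length on the first and the last line.

Take three placed arcs under the product measure, with initial points $p_j$ and end points $q_j$. Restrict to $d_h(q_{j-1},p_j)<\varrho$ for all $j$, divide by $(\pi\varrho^2)^3$, and let $\varrho\downarrow0$. We test against continuous functions supported near a nondegenerate marked convex polygon and compute the limit in two ways.

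First fix all the lines. The points $q_{j-1}$ and $p_j$ move on two lines which cross at the angle $\vartheta_j$, so integrating over them gives the factor $1/\sin\vartheta_j$. The limit is the product measure $\nu^n$ on the ordered side lines of marked polygons, divided by $\sin\vartheta_1\sin\vartheta_2\sin\vartheta_3$.

Next fix the three arcs up to isometry, and the position $g_1$ of the first. The conditions at $z_2$ and $z_3$ fix the initial points of the other two arcs and leave two rotation angles free. Rotation about $z_2$ moves $q_3$ at speed $\sinh\ell_1$, orthogonally to $[z_1,z_2]$. Rotation about $z_3$ moves it at speed $\sinh\ell_3$, orthogonally to $[z_1,z_3]$. The Jacobian is $\sinh\ell_1\sinh\ell_3\sin\gamma_1=\Delta$, so the limit is $\Delta^{-1}\,\dd g_1\,\Lambda^3$.

Comparing the two limits, we find that the measure induced by the side lines on marked polygons is
\[
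\frac{\sin\vartheta_1\sin\vartheta_2\sin\vartheta_3}\Delta\,\dd g_1\,\Lambda^3(\dd(\Gamma_1,\Gamma_2,\Gamma_3)).
\]
We insert this into \eqref{eq:Mecke}, where the factor $1/n!$ cancels the number of labellings of the lines. By unimodularity, the positions $g_1$ for which the polygon contains $o$ have measure $2\pi A$. This completes the proof.\qed

\end{document}
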